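\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Lip}{Lip}
\allowdisplaybreaks

\title{ON NON-LIPSCHITZ MINIMIZERS\\ OF SCALAR AUTONOMOUS FUNCTIONALS\\ WITH $(p,q)$-GROWTH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the gap condition in Marcellini's Lipschitz regularity theorem cannot be removed, even for H\"older continuous minimizers and even when $p$ exceeds the dimension. For every $n\ge66$, $p>1$ and $q\ge c_0p$, where $c_0$ is an absolute constant, we construct a smooth integrand $F$ on $\R^n$ with
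\[
\nu(1+|z|^2)^{\frac{p-2}{2}}I\le D^2F(z)\le\nu^{-1}(1+|z|^2)^{\frac{q-2}{2}}I
\]
and a H\"older continuous scalar minimizer of $\int F(Du)$ whose gradient is not locally in $L^q$. The counterexamples of Giaquinta and Marcellini are unbounded and require $p<n-1$. We also construct, for $n\ge6$, a non-Lipschitz scalar minimizer for a smooth integrand with $D^2F>0$ that is uniformly close to $|z|^2$ on all of $\R^n$. The proofs rest on a concentration of the flux at the neck of an anisotropic minimal graph, which is repeated in independent groups of variables.
\end{abstract}

\section{Introduction}
\subsection{Background}
We study the gradient regularity of scalar minimizers of
\begin{equation}\label{eq:functional}
\int_\Omega F(Du)\,dx,\qquad u:\Omega\to\R,
\end{equation}
where $\Omega\subset\R^n$ is open and $F\in C^\infty(\R^n)$ is convex. Write $\br z=(1+|z|^2)^{1/2}$. The $(p,q)$-growth conditions of Marcellini \cite{Ma1,Ma2} are
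\begin{equation}\label{eq:pq}
\nu\br z^p\le F(z)\le\nu^{-1}\br z^q,
\qquad
\nu\br z^{p-2}I\le D^2F(z)\le\nu^{-1}\br z^{q-2}I,
\end{equation}
with $1<p\le q<\infty$ and $\nu>0$.

Regularity theorems under nonstandard growth usually require that $q$ be close to $p$. For the double phase integrand $|z|^p+a(x)|z|^q$ with $a\in C^{0,\alpha}$, the condition is $q/p\le1+\alpha/n$ (see \cite{CoM}). Its strict form is assumed in the self-improvement theorems for very weak solutions of Baasandorj, Byun and Kim \cite{BBK} and of Kaiho \cite{Ka}. In that setting the need for a gap condition is understood: Esposito, Leonetti and Mingione \cite{EsLM} used the dependence on $x$ to produce minimizers with $Du\notin L^q_{loc}$.

The original problem \eqref{eq:functional}, \eqref{eq:pq} is less well understood. Marcellini \cite{Ma2} proved local Lipschitz continuity for $q/p<1+2/n$. Bella and Sch\"affner \cite{BS1,BS2} improved this, for $n\ge3$, to
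\begin{equation}\label{eq:BS}
\frac qp<1+\frac2{n-1};
\end{equation}
see \cite{Sc} for $n=2$. For bounded minimizers the condition $q<p+2$ is available as well (see \cite{BF,AT}). For minimizers in $C^{0,\alpha}$, higher integrability is known for gaps $q-p$ of order $(1-\alpha)^{-1}$ (see \cite{DeM}). In the opposite direction, the examples of Giaquinta \cite{Gia} and Marcellini \cite{Ma2} show that regularity fails if
\begin{equation}\label{eq:GM}
\frac1p-\frac1q>\frac1{n-1}.
\end{equation}
These minimizers are unbounded. Hirsch and Sch\"affner \cite{HS} proved, for doubling integrands, that \eqref{eq:GM} is exactly the range in which unbounded minimizers occur.

The distance between \eqref{eq:BS} and \eqref{eq:GM} is large, and the optimality of the sufficient conditions is left open in \cite{BS2,Sc}. If $p\ge n-1$, no $q$ satisfies \eqref{eq:GM}. As far as we know, no counterexample was available for such $p$, and no bounded counterexample was available for any $p$. Moreover, Bousquet and Brasco \cite{BB} proved that bounded minimizers of $\sum_i\int|\partial_iu|^{p_i}$ are locally Lipschitz for all $p_i\ge2$. This leads to the following question. \emph{Is a gap condition needed only to make the minimizer bounded, or is there a separate obstruction at the level of the gradient?} We show that there is a separate obstruction.

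A related question arises for $p=q$. Minimizers are then H\"older continuous under the growth bounds on $F$ alone. They are locally Lipschitz if $F$ is uniformly convex in the sense of Fonseca and Fusco \cite{FF}, or if $D^2F$ has a positive definite limit at infinity, by Chipot and Evans \cite{CE}. We show that smoothness, strict convexity and quadratic growth are not sufficient.

Among the closest earlier examples are those of Mooney \cite{Mo1}, which are Lipschitz but not $C^1$, and the recent non-Lipschitz generalized minimizers of planar area-type functionals of De Filippis \cite{De}. For vector-valued maps, Lipschitz continuity fails even under uniform ellipticity (see \cite{SY}).

\subsection{Main theorems}
\begin{dfn}
A function $u\in W^{1,1}_{loc}(\Omega)$ is a local minimizer of \eqref{eq:functional} if $F(Du)\in L^1_{loc}(\Omega)$ and
\[
\int_{\operatorname{supp}\varphi}F(Du)\le\int_{\operatorname{supp}\varphi}F(Du+D\varphi)
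\]
for every $\varphi\in W^{1,1}(\Omega)$ with compact support.
\end{dfn}

\begin{thm}\label{thm:main}
There is an absolute constant $c_0$ with the following property. Let
\[
n\ge66,\qquad p>1,\qquad\alpha\in(0,1),\qquad q\ge c_0\max\Big\{p,\frac1{1-\alpha}\Big\}.
\]
Then there exist $F\in C^\infty(\R^n)$ satisfying \eqref{eq:pq} for some $\nu>0$, and a local minimizer $u$ of \eqref{eq:functional} in the unit ball $B_1\subset\R^n$, such that
\[
u\in C^{0,\alpha}(B_1)\qquad\text{and}\qquad Du\notin L^q_{loc}(B_1).
\]
In particular, $u$ is not locally Lipschitz.
\end{thm}

Let $q^*(n,p)$ be the supremum of all $q$ such that, for every smooth $F$ with \eqref{eq:pq}, all bounded local minimizers are locally Lipschitz. Theorem~\ref{thm:main} with $\alpha=1-1/p$ and the sufficiency of \eqref{eq:BS} give the following.

\begin{cor}\label{cor:main}
For every $n\ge66$ and $p>1$,
\[
1+\frac2{n-1}\le\frac{q^*(n,p)}p\le c_0.
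\]
\end{cor}

Thus a bound on the ratio $q/p$ is necessary for every $p$, and the condition $\frac1p-\frac1q\le\frac1{n-1}$ does not imply Lipschitz continuity under \eqref{eq:pq}. Our second theorem concerns standard growth.

\begin{thm}\label{thm:quadratic}
Let $n\ge6$ and $\eps>0$. There exists $F\in C^\infty(\R^n)$ with
\[
D^2F(z)>0\quad\text{and}\quad\big|F(z)-|z|^2\big|\le\eps\qquad\text{for all }z\in\R^n,
\]
such that \eqref{eq:functional} has a local minimizer in $B_1$ which is not locally Lipschitz.
\end{thm}

\begin{rem}
For an integrand as in Theorem \ref{thm:quadratic}, the harmonic replacement $h$ of a minimizer $u$ in a ball $B$ satisfies $\fint_B|Du-Dh|^2\le2\eps$. Campanato's iteration then gives $Du\in BMO_{loc}$. The theorem shows that $BMO$ cannot be replaced by $L^\infty$.
\end{rem}

\begin{rem}
We do not determine the exact value of $q^*(n,p)$. The dimensions $66$ and $6$ have not been optimized, and the value of $c_0$ given by the proof is very large. The integrand in Theorem \ref{thm:main} is not doubling; this property is not part of \eqref{eq:pq}.
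\end{rem}

\subsection{Outline of proof}
The gradient of a scalar minimizer obeys a maximum principle, so a singularity has to reach the boundary. As in \cite{Gia,Ma2}, ours lies on a line, in whose direction the integrand is very stiff. Let $n=N+1$, and let $G$ be convex on $\R^N$ and nondecreasing in a direction $\ee$. For the integrand $G(z+|\zeta|\ee)$, a Lipschitz function $v$ independent of the last variable is a minimizer as soon as there is a flux $\sigma$ with
\begin{equation}\label{eq:reduced}
\sigma\in\partial G(Dv)\qquad\text{and}\qquad|\dv\sigma|\le\sigma\cdot\ee.
\end{equation}
We construct solutions of \eqref{eq:reduced} whose gradients run to infinity along $\ee$. Inside a set on which $G$ is affine, the gradient can be increased at no cost. The difficulty is to pass to the next such set, since the flux must then grow over a short distance while its divergence stays small.

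The basic step takes place in $\R^5$. It raises the flux from order $1$ to order $K$ and keeps the divergence bounded independently of $K$. It uses a nonflat entire anisotropic minimal graph, whose normal at the origin is far from its normals at infinity. Nonflat entire minimal graphs were found by Bombieri, De Giorgi and Giusti \cite{BDG} for the area, and by Mooney \cite{Mo2} and Mooney and Yang \cite{MY} for anisotropic integrands. The idea of fixing a quadratic saddle and taking a solution of the wave equation as the integrand comes from \cite{Mo2}. This step is enough for Theorem \ref{thm:quadratic}.

For Theorem \ref{thm:main} the flux must also absorb the contribution of a uniformly convex term $\br z^p$. One step gains a factor $K$ in the flux, but it costs a factor $K^{12}$ in the second derivatives. The main observation is that, if the step is repeated in new variables, \emph{the gains multiply and the costs do not}. Thirteen repetitions therefore give a net gain. This explains the dimension $66=5\cdot13+1$.

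Section 2 contains three auxiliary lemmas. The concentration of the flux is carried out in Section 3. In Section 4 we iterate it on shrinking balls, smooth the integrand, and show by comparison that the singularity survives. The smoothing lemma is proved in the Appendix.

\section{Preliminaries}
The letter $c$ stands for a constant that may change from line to line. In Section~3 it depends at most on the integer $k$ introduced there. The open ball with center $z$ and radius $r$ is $B(z,r)$, and $B_r=B(0,r)$. We write $r_+=\max\{r,0\}$.

For a bounded vector field $\sigma$ and a bounded function $g\ge0$, the inequality $|\dv\sigma|\le g$ means that $|\int\sigma\cdot D\varphi|\le\int g|\varphi|$ for all test functions $\varphi$. Equivalently, the distribution $\dv\sigma$ is a function whose modulus is at most $g$ a.e.

We shall repeatedly use two facts about the subdifferential of a convex function $f$.
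\begin{description}
\item[(S1)] If $g\le f$ is convex and $g(z)=f(z)$, then $\partial g(z)\subset\partial f(z)$.
\item[(S2)] If $f$ is positively $1$-homogeneous, then $\partial f(z)=\{\xi\in\partial f(0):\xi\cdot z=f(z)\}$.
\end{description}

\subsection{Gluing under a convex gradient constraint}
Throughout the paper, $\beta\in C^\infty(\R)$ is a fixed convex function with $\beta(r)=0$ for $r\le-1$ and $\beta(r)=r$ for $r\ge1$. Then $0\le\beta'\le1$ and $r_+\le\beta(r)\le r_++1$.

\begin{lem}\label{lem:glue}
Let $f,g$ and $\psi\ge0$ be smooth functions on $\R^d$, and let $\eps>0$. There is a smooth function $v$ such that
\begin{description}
\item[(i)] $|v-f|\le\psi$, and $v=g$ wherever $|g-f|\le\psi-\eps$;
\item[(ii)] $Dv\in\conv\{Dg,\,Df+D\psi,\,Df-D\psi\}$ at every point;
\item[(iii)] $|D^2v|\le|D^2f|+|D^2g|+|D^2\psi|+c\eps^{-1}(|Dg-Df|+|D\psi|)^2$.
\end{description}
\end{lem}

\begin{proof}
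Put $r^\pm=(g-f\pm\psi)/\eps$ and $v=f-\psi+\eps\beta(r^+)-\eps\beta(r^-)$. Then (i) follows from the properties of $\beta$. Moreover,
\[
Dv=\big(\beta'(r^+)-\beta'(r^-)\big)Dg+\beta'(r^-)(Df+D\psi)+\big(1-\beta'(r^+)\big)(Df-D\psi).
\]
The three coefficients are nonnegative and add up to $1$. This proves (ii), and one more differentiation gives (iii).
\end{proof}

\subsection{Mollification with variable radius}
Let $\varphi\in C_c^\infty(B_1)$ be an even, nonnegative function on $\R^n$ with integral $1$.

\begin{lem}\label{lem:smooth}
Let $f:\R^n\to\R$ be convex, and let $\varrho\in C^\infty(\R^n)$ satisfy $0<\varrho\le1$ and $|D\varrho|\le\frac12$. Set
\[
f_\varrho(z)=\int f(z+\varrho(z)\xi)\varphi(\xi)\,d\xi,\qquad\mathcal L(z)=\Lip\big(f|_{B(z,2)}\big).
\]
Then $f_\varrho\in C^\infty(\R^n)$ and
\[
0\le f_\varrho-f\le\mathcal L\varrho,\qquad|D^2f_\varrho|\le c(n)\mathcal L\big(\varrho^{-1}+|D^2\varrho|\big).
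\]
If $m\ge0$ and $f-\frac m2|\cdot|^2$ is convex on $B(z,2)$, then
\[
D^2f_\varrho(z)\ge\Big(\frac m4-\mathcal L(z)|D^2\varrho(z)|\Big)I.
\]
\end{lem}
The proof is given in the Appendix.

\subsection{A level set lemma}
The following argument of De Giorgi type is classical.
\begin{lem}\label{lem:level}
Let $A\subset\R^n$ be measurable with $|A|\le1$, let $w\in L^1(A)$ and $d>0$. If
\[
\int_A(w-r)_+\le d\,|\{w>r\}|^{1+\frac1{2n}}\qquad\text{for all }r\ge0,
\]
then $w\le(2n+1)d$ a.e.
\end{lem}

\begin{proof}
The function $g(r)=\int_A(w-r)_+$ is Lipschitz, $g(0)\le d$, and
\[
-g'(r)=|\{w>r\}|\ge(g(r)/d)^{\frac{2n}{2n+1}}\qquad\text{for a.e. }r>0.
\]
Hence $(g/d)^{1/(2n+1)}$ decreases with speed at least $1/((2n+1)d)$ as long as it is positive.
\end{proof}

We shall verify its hypothesis by means of the inequality
\begin{equation}\label{eq:Gagliardo}
\int|w|\le|\{w\ne0\}|^{\frac1n}\prod_{i=1}^n\Big(\int|\partial_iw|\Big)^{\frac1n},
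\end{equation}
valid for compactly supported $w\in W^{1,1}(\R^n)$. It follows from the inequalities of H\"older and Gagliardo--Nirenberg.

\section{Concentration of the flux}\label{sec:flux}
Points of $\R^5=\R^3\times\R\times\R$ are written $X=(x,s,t)$, and the corresponding gradient variable is $z=(y,a,b)$. The last two coordinate vectors are $e_s$ and $e_t$. For a large parameter $K$ we put
\[
T(x,s,t)=(K^3x,K^3s,K^2t).
\]
On $\R^{5k}=(\R^5)^k$, the map $T$ acts on each factor, and we set
\[
\ee=(e_t,\dots,e_t),\qquad\Co=\big\{(y_i,a_i,b_i)_{i=1}^k:\ b_i\ge|y_i|+|a_i|\text{ for all }i\big\}.
\]
Then $\Co$ is a closed convex cone, and
\begin{equation}\label{eq:cone}
2r\ee+\overline{B_r}\subset\Co\qquad\text{for all }r>0.
\end{equation}

\subsection{A saddle in five dimensions}
For $(y,a)\in\R^3\times\R$, let
\[
H(y,a)=\fint_{S^2}|\xi\cdot y+a|\,d\xi=
\begin{cases}
|a|&\text{if }|a|\ge|y|,\\[1mm]
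\dfrac{|y|^2+a^2}{2|y|}&\text{if }|a|<|y|.
\end{cases}
\]
The formula holds because $\xi\cdot y$ is uniformly distributed on $[-|y|,|y|]$. The gradient $DH$ is bounded and locally Lipschitz on $\{y\ne0\}$. It equals $(0,\operatorname{sign}a)$ for $|a|\ge|y|>0$, while
\begin{equation}\label{eq:wave}
\Delta_yH=H_{aa}=\frac1{|y|},\qquad|D_yH_a|\le\frac1{|y|}\qquad\text{for }|a|<|y|.
\end{equation}
We define
\begin{equation}\label{eq:Phi}
\begin{split}
\Phi(y,a,b)&=\fint_{S^2}\max\{|\xi\cdot y+a|,Kb\}\,d\xi\\
&=\tfrac12H(y,a+Kb_+)+\tfrac12H(y,a-Kb_+).
\end{split}
\end{equation}
This function is convex, positively $1$-homogeneous and nondecreasing in $b$. It satisfies
\begin{equation}\label{eq:Phi-prop}
\begin{gathered}
\max\{|y|/2,\,|a|,\,Kb\}\le\Phi\le|y|+|a|+Kb_+,\\
\Phi=H(y,a)\ \text{ if }b\le0,\qquad\Phi=Kb\ \text{ if }Kb\ge|y|+|a|.
\end{gathered}
\end{equation}
On $\{y\ne0\}$ it has the locally Lipschitz gradient
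\begin{equation}\label{eq:DPhi}
D\Phi=\frac12\sum_\pm\big(D_yH,\,H_a,\,\pm KH_a\big)(y,a\pm Kb_+).
\end{equation}
The last component vanishes for $b\le0$, and the other components are bounded independently of $K$.

Fix $h\in C^\infty(\R)$ with $-1\le h'\le0$, $h=0$ on $[-2,2]$ and $h'(t)=-1$ for $|t|\ge3$.

\begin{lem}\label{lem:saddle}
There is an absolute constant $c$ such that, for every $K\ge c$, there exist $\phi\in C_c^\infty(B_c)$ and a bounded Borel vector field $\tau$ on $\R^5$ with the following properties.
\begin{description}
\item[(i)] $|D^l\phi|\le cK^{6l}$ for $l=0,1,2$. Moreover, $\tau=e_s$ outside $B_c$ and $|\dv\tau|\le c$.
\item[(ii)] For every $\theta\in[0,1]$ and a.e.\ $X$, the vector $z=(y,a,b)=h'(t)e_t+\theta D\phi(X)$ satisfies
\[
\tau(X)\in\partial\Phi(z)\qquad\text{and}\qquad\Phi(z)+b\ge-2.
\]
\item[(iii)] If $|TX|\le\frac18$ and $|E|\le\frac1{32}$, then $(y,a,b)=D\phi(X)+TE$ satisfies $Kb\ge|y|+|a|$.
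\end{description}
\end{lem}

\begin{proof}
\textbf{Step 1: definitions.} Take $\gamma\in C^\infty(\R)$ such that $\gamma(s)=-s^2/2$ for $|s|\le1$, $\gamma(s)\to\infty$ as $|s|\to\infty$, and all zeros of $\gamma$ other than $0$ are simple. Let $U_0(x,s)=\frac12|x|^2+\gamma(s)$. By compactness there is $\eps_0>0$ such that
\begin{equation}\label{eq:regular}
|x|+|\gamma'(s)|\ge\eps_0\qquad\text{whenever }|U_0|\le2\eps_0\text{ and }|s|\ge1.
\end{equation}
Let $\eta(x,s)$ be a smooth cut-off function with values in $[0,1]$, equal to $1$ on $\{|U_0|\le\eps_0\}$ and supported in the compact set $\{|U_0|\le2\eps_0\}$.

Take $0\le\omega\in C_c^\infty((-2,2))$ with $\omega=1$ on $[-1,1]$. Since $\omega\ge0$ and $\omega''$ is bounded, $|\omega'|\le c\sqrt\omega$. Define
\begin{equation}\label{eq:U}
U(x,s,t)=U_0(x,s)+K^{-4}\int_0^t\omega-\frac12K^{-2}\omega'(t)|x|^2.
\end{equation}
Then
\begin{equation}\label{eq:DU}
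D_xU=(1-K^{-2}\omega')x,\qquad\partial_sU=\gamma',\qquad\partial_tU=K^{-4}\omega-\frac12K^{-2}\omega''|x|^2.
\end{equation}
For large $K$ we have $|x|/2\le|D_xU|\le2|x|$, the variables $(x,s)$ are bounded by an absolute constant on $\{U\le1\}$, and $\eta=1$ on $\{|U|\le2K^{-6}\}$.

Let $\Theta\in C^\infty(\R)$ vanish on $[2,\infty)$ and be constant on $(-\infty,-2]$, with $0\le\Theta'\le\frac18$ and $\Theta'=\frac18$ on $[-1,1]$. Thus $|\Theta|\le\frac12$. Let $\eta_1\in C_c^\infty((-4,4);[0,1])$ equal $1$ on $[-3,3]$, with $|\eta_1'|\le2$. We set
\[
\phi=\eta_1(t)\,\Theta(K^6U),\qquad\Sigma=D\Phi(DU),\qquad
\tau=\begin{cases}\eta\Sigma+(1-\eta)e_s&\text{if }|t|<4,\ x\ne0,\\ e_s&\text{otherwise.}\end{cases}
\]
All assertions of (i), except the bound on the divergence, are clear.

\smallskip
\textbf{Step 2: the divergence.} The field $\Sigma$ is locally Lipschitz on $\{x\ne0\}$. We claim that
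\begin{equation}\label{eq:divSigma}
|\dv\Sigma|\le c\qquad\text{a.e. on }\{|U_0|\le2\eps_0\}.
\end{equation}
We use that two Lipschitz functions have the same derivatives a.e.\ on the set where they agree.

First consider the set where $\partial_tU>0$, and write $\partial_\pm=\partial_s\pm K\partial_t$. By \eqref{eq:DPhi}, $\dv\Sigma=\frac12(I_++I_-)$, where
\[
I_\pm=\dv_x\big[D_yH(D_xU,\partial_\pm U)\big]+\partial_\pm\big[H_a(D_xU,\partial_\pm U)\big].
\]
We have $I_\pm=0$ a.e.\ on $\{|\partial_\pm U|\ge|D_xU|\}$. On the complementary set,
\[
I_\pm=(1-K^{-2}\omega')\Delta_yH+H_{aa}\,\partial_\pm^2U+2D_yH_a\cdot D_x\partial_\pm U,
\]
and \eqref{eq:DU} gives
\[
\partial_\pm^2U=\gamma''+K^{-2}\omega'-\tfrac12\omega'''|x|^2,\qquad D_x\partial_\pm U=\mp K^{-1}\omega''x.
\]
By \eqref{eq:wave} the two terms containing $\omega'$ cancel, and so
\begin{equation}\label{eq:Ipm}
|I_\pm|\le c+c\,\frac{|1+\gamma''(s)|}{|x|}.
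\end{equation}
The last term vanishes if $|s|\le1$. If $|s|>1$, then $|\partial_\pm U|<|D_xU|$ and $K|\partial_tU|\le c/K$ give $|\gamma'|\le2|x|+c/K$. Hence $|x|\ge\eps_0/4$ by \eqref{eq:regular}. In both cases $|I_\pm|\le c$.

On the set where $\partial_tU\le0$, we have $\Sigma=(DH(D_xU,\gamma'),0)$. Its divergence vanishes a.e.\ where $|\gamma'|\ge|D_xU|$, and elsewhere it equals
\[
\frac{1+\gamma''-K^{-2}\omega'}{|D_xU|}.
\]
The contribution of $1+\gamma''$ is bounded as before. The inequality $\partial_tU\le0$ implies $\omega\le cK^2|x|^2$, and therefore $|\omega'|\le cK|x|$. This proves \eqref{eq:divSigma}.

Since $\eta$ does not depend on $t$, the term $D\eta\cdot(\Sigma-e_s)$ is bounded independently of $K$. The set $\{x=0\}$ has codimension $3$ and $\tau$ is bounded, so this set does not contribute to the distributional divergence. Neither do the hyperplanes $\{t=\pm4\}$, because $\tau\cdot e_t=0$ for $|t|\ge2$. Hence $|\dv\tau|\le c$.

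\smallskip
\textbf{Step 3: proof of (ii).} Let $x\ne0$. Both $\Sigma$ and $e_s$ belong to the convex set $\partial\Phi(0)$, and hence so does $\tau$. By (S2), the inclusion in (ii) is equivalent to $\tau\cdot z=\Phi(z)$. Put
\[
\lambda=\theta\eta_1K^6\Theta'(K^6U)\ge0,
\]
and note that $\tau=\Sigma$ if $\lambda>0$.

If $|t|\le2$, then $z=\lambda DU$, and $\tau\cdot z=\Phi(z)$ by homogeneity. Since $x$ is bounded where $\lambda>0$, we also have, for large $K$,
\[
\Phi(z)+b\ge\lambda\big(|x|/4-cK^{-2}|x|^2\big)\ge0.
\]

If $|t|>2$, then $DU=(DU_0,0)$ and $\tau\cdot e_t=0$. Moreover, $z=(\lambda DU_0,b)$ with $b=h'+\theta\eta_1'\Theta\in[-2,0]$. Therefore $\tau\cdot z=\lambda H(DU_0)=\Phi(z)$ and $\Phi(z)+b\ge-2$.

\smallskip
\textbf{Step 4: proof of (iii).} If $|TX|\le\frac18$, then $U=\frac12(|x|^2-s^2)+K^{-4}t$ and $K^6|U|\le1$. Hence $D\phi=\frac18K^6(x,-s,K^{-4})$, and
\[
|y|+|a|\le\Big(\frac1{32}+\frac2{32}\Big)K^3=\Big(\frac18-\frac1{32}\Big)K^3\le Kb.\qedhere
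\]
\end{proof}

\subsection{Repetition in new variables}
The next proposition is the main step. The size of the flux in (A1) grows with $k$, whereas the exponents in (A2) do not. The parameter $\theta$ allows us to cut off the construction in additional variables. Below, $D$ and $\dv$ act on the space variables only.

\begin{prop}\label{prop:blocks}
For every $k\in\N$ there is $c=c(k)\ge1$ with the following property. Let $K\ge c$ and $1\le\kappa\le K$. Then there exist a convex function $\Psi\ge0$ on $\R^{5k}$, an affine function $L\le\Psi$, a smooth function $v_\theta(X)$ and a bounded Borel field $\sigma_\theta(X)$, both defined for $(\theta,X)\in[0,1]\times\R^{5k}$, such that:
\begin{description}
\item[(A1)] $\Psi$ is nondecreasing in the direction $\ee$, $\Psi=0$ on $B_{1/c}-\Co$, and $\Psi=L$ on $c\ee+\Co$. Moreover,
\[
\Lip\Psi\le cK\kappa^{k-1},\qquad DL\cdot\ee\ge K\kappa^{k-1}.
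\]
\item[(A2)] $v_\theta(X)$ and $\sigma_\theta(X)$ vanish if $\theta=0$ or $|X|\ge c$, and $|\partial_\theta^iD^lv_\theta|\le cK^{6l}$ for $i+l\le2$.
\item[(A3)] For every $\theta$, we have $\sigma_\theta\in\partial\Psi(Dv_\theta)$ a.e.\ and
\[
|\dv\sigma_\theta|\le c\Big(1+\frac\kappa K\,\sigma_\theta\cdot\ee\Big).
\]
\item[(A4)] If $|TX|\le1/c$ and $|E|\le1/c$, then $\Psi=L$ at the point $Dv_1(X)+TE$.
\end{description}
\end{prop}

Note that these properties imply $\sigma_\theta\cdot\ee\ge0$ a.e.\ and
\begin{equation}\label{eq:top}
\sigma_1=DL\qquad\text{a.e. on }\{|TX|\le1/c\}.
\end{equation}

\begin{proof}
Fix smooth functions $\alpha_1,\alpha_2:[0,1]\to[0,1]$ with $\alpha_1(0)=0$, $\alpha_1=1$ on $[\frac12,1]$, $\alpha_2=0$ on $[0,\frac12]$ and $\alpha_2(1)=1$. We argue by induction on $k$.

\smallskip
\textbf{Step 1: the case $k=1$.} Let $\phi,\tau$ and the ball $B=B_c$ be given by Lemma~\ref{lem:saddle}. Put $z_0=e_s-7e_t$. For $z=(y,a,b)$, define
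\begin{equation}\label{eq:Psi1}
\Psi(z-z_0)=\beta\big(\Phi(z)+b+3\big),\qquad L(z-z_0)=(K+1)b+3.
\end{equation}
Then $\Psi$ is convex, nonnegative and nondecreasing in $b$, and $\Lip\Psi\le cK$. By \eqref{eq:Phi-prop} we have $L\le\Psi$, with equality at $z-z_0$ whenever $Kb\ge|y|+|a|$. In particular, $\Psi=L$ on $8e_t+\Co$. If $z\in z_0+B_{1/2}-\Co$, then $b<0$ and $|y|+|a|+b\le-5$, so that $\Psi(z-z_0)=0$. This proves (A1).

Choose $0\le\psi\in C_c^\infty(\R^5)$ with $|D\psi|\le\frac12$ and $\psi\ge1+|h(t)-z_0\cdot X|$ on $B$. Lemma \ref{lem:glue} with $f=z_0\cdot X$, $g=h(t)$ and $\eps=1$ gives a function $z_0\cdot X+\phi_0$, where $\phi_0\in C_c^\infty(\R^5)$ is independent of $K$. It satisfies $z_0+D\phi_0=h'(t)e_t$ on $B$. Both $z_0$ and all values of $z_0+D\phi_0$ lie in the convex set $\{|y|\le a,\ b\le0\}$, on which $\Phi=a$. We put
\[
v_\theta=\alpha_1(\theta)\phi_0+\alpha_2(\theta)\phi.
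\]

For $\theta\le\frac12$, write $(y,a,b)=z_0+\alpha_1D\phi_0$ and set
\[
\sigma_\theta=\beta'(a+b+3)(e_s+e_t).
\]
This field is smooth, is independent of $K$, and vanishes where $\alpha_1D\phi_0=0$. Since $\Phi\ge a$ everywhere, (S1) gives $\sigma_\theta\in\partial\Psi(Dv_\theta)$.

For $\theta>\frac12$, set $\sigma_\theta=\sigma_{1/2}+\tau-e_s$. Outside $B$, the pair $(v_\theta,\sigma_\theta)$ coincides with $(v_{1/2},\sigma_{1/2})$. In $B$ we have
\[
\sigma_\theta=\tau+e_t,\qquad z_0+Dv_\theta=h'(t)e_t+\alpha_2D\phi.
\]
By Lemma \ref{lem:saddle}\,(ii), the argument of $\beta$ in \eqref{eq:Psi1} is at least $1$ at this vector, and $\sigma_\theta\in\partial\Psi(Dv_\theta)$. Now (A2) and (A3) follow from Lemma \ref{lem:saddle}\,(i), and (A4) from Lemma \ref{lem:saddle}\,(iii).

\smallskip
\textbf{Step 2: the induction step.} Let $(\bar\Psi,\bar L,\bar v,\bar\sigma)$ be the objects of Step 1, with constant $\bar c$. Let $(\hat\Psi,\hat L,\hat v,\hat\sigma)$ be the objects on $\R^{5(k-1)}$, with constant $\hat c$. We write points as $(X,Y)\in\R^5\times\R^{5(k-1)}$ and make three successive choices, all independent of $K$ and $\kappa$:
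\begin{itemize}
\item $\chi_0\in C_c^\infty(B_{1/\bar c};[0,1])$ with $\chi_0=1$ on $B_{1/(2\bar c)}\subset\R^5$;
\item $\lambda\in(0,1]$ with $\lambda\hat c\,|D\chi_0|\le1/\bar c$;
\item $\eta\in C_c^\infty(\R^{5(k-1)};[0,1])$ with $\eta=1$ on $B_{\hat c}$ and $\bar c\,|D\eta|<\lambda/\hat c$.
\end{itemize}
With $\chi(X)=\chi_0(TX)$ and $\alpha_i=\alpha_i(\theta)$, define
\begin{align}
\Psi(z,z')&=\max\big\{\bar\Psi(z),\ \bar L(z)+\kappa\lambda\hat\Psi(z'/\lambda)\big\},\label{eq:Psik}\\
L(z,z')&=\bar L(z)+\kappa\lambda\hat L(z'/\lambda),\notag\\
v_\theta(X,Y)&=\bar v_{\alpha_1\eta(Y)}(X)+\lambda\,\hat v_{\alpha_2\chi(X)}(Y),\label{eq:vk}\\
\sigma_\theta(X,Y)&=\big(\bar\sigma_{\alpha_1\eta(Y)}(X),\ \kappa\,\hat\sigma_{\alpha_2\chi(X)}(Y)\big).\notag
\end{align}
The inequality $L\le\Psi$ and property (A1) follow from the induction hypothesis, because $\bar L\le\bar\Psi$ and $\hat\Psi\ge0$. Property (A2) follows from the chain rule and $|D^l\chi|\le cK^{3l}$.

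To prove the inclusion in (A3), let
\[
A=\{(X,Y):\alpha_2\chi(X)>0,\ |Y|<\hat c\}.
\]
Outside $A$, the second term of \eqref{eq:vk} has zero gradient, since $D\chi=0$ where $\chi=0$. The second component of $\sigma_\theta$ also vanishes there. Moreover, $|D_Yv_\theta|\le\bar c|D\eta|<\lambda/\hat c$, so that $\hat\Psi(D_Yv_\theta/\lambda)=0$. Thus the first entry of \eqref{eq:Psik} attains the maximum, and $\sigma_\theta\in\partial\Psi(Dv_\theta)$ by (S1).

On $A$ we have $\alpha_1\eta=1$ and $|TX|\le1/\bar c$. Hence
\[
D_Xv_\theta=D\bar v_1(X)+TE,\qquad D_Yv_\theta=\lambda D\hat v_{\alpha_2\chi(X)}(Y),
\]
where $|E|\le\lambda\hat c|D\chi_0|\le1/\bar c$. By (A4) for $k=1$, we have $\bar\Psi=\bar L$ at $D_Xv_\theta$. Thus the second entry of \eqref{eq:Psik} attains the maximum. The first component of $\sigma_\theta$ is $D\bar L$ by \eqref{eq:top}, and (S1) again gives $\sigma_\theta\in\partial\Psi(Dv_\theta)$.

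The divergence involves only $X$-derivatives of the first component and $Y$-derivatives of the second. So Fubini's theorem yields, with the subscripts omitted,
\[
|\dv\sigma_\theta|\le\bar c\Big(1+\frac\kappa K\bar\sigma\cdot e_t\Big)+\hat c\,\kappa\Big(1+\frac\kappa K\hat\sigma\cdot\ee\Big)\mathbf 1_A.
\]
On $A$ we have $\bar\sigma\cdot e_t\ge K$, that is, $\kappa\le\frac\kappa K\bar\sigma\cdot e_t$. Since $\sigma_\theta\cdot\ee=\bar\sigma\cdot e_t+\kappa\,\hat\sigma\cdot\ee$ is a sum of nonnegative terms, (A3) follows.

Finally, if $|T(X,Y)|$ is less than a small constant, then $\chi=\eta=1$ near $(X,Y)$. Hence $Dv_1=(D\bar v_1(X),\lambda D\hat v_1(Y))$, and (A4) follows from the same property of the two factors.
\end{proof}

\subsection{Passage to a larger gradient}
We now use the room provided by (A4) to move the gradient in the direction $\ee$.

\begin{prop}\label{prop:step}
For every $k\in\N$ there is $c_*=c_*(k)\ge1$ with the following property. Let $K\ge c_*$, $1\le\kappa\le K$ and $M\ge1$, and put $\rho=K^{-12}/c_*$. Then there exist a convex function $\Psi\ge0$ on $\R^{5k}$, an affine function $L\le\Psi$, a function $v\in C_c^\infty(B_1)$ and a bounded field $\sigma$ with compact support in $B_1$, such that:
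\begin{description}
\item[(B1)] $\Psi$ is nondecreasing in the direction $\ee$, $\Psi=0$ on $B_\rho-\Co$, and $\Psi=L$ on $c_*\ee+\Co$. Moreover, $\Lip\Psi\le c_*K\kappa^{k-1}$ and $DL\cdot\ee\ge K\kappa^{k-1}$.
\item[(B2)] $\sigma\in\partial\Psi(Dv)$ a.e.\ and $|\dv\sigma|\le c_*(1+\frac\kappa K\sigma\cdot\ee)$.
\item[(B3)] $|v|\le c_*$ and $Dv\in\conv(B_{c_*}\cup\{M\ee\})$. On $B_{\rho/M}$ we have $Dv=M\ee$ and $\sigma=DL$ a.e.
\item[(B4)] At almost every point, either $|Dv|+|D^2v|\le c_*$, or $\sigma=DL$ and $|D^2v|\le c_*M^2K^{12}$.
\item[(B5)] If $k=1$, then $|\Psi(y,a,b)-(K+1)b_+|\le1+|y|+|a|$.
\end{description}
\end{prop}

\begin{proof}
Take the objects and the constant $c$ of Proposition \ref{prop:blocks}. Choose $\eps=\eps(k)>0$ and $0\le\psi_0\in C_c^\infty(B_{1/c})$ with $|D\psi_0|\le1/c$ and $\psi_0=2\eps$ on $B_{1/(2c)}$. Let $\tilde v$ be given by Lemma \ref{lem:glue} with
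\[
f=v_1,\qquad g(X)=v_1(0)+K^{12}M\,\ee\cdot X,\qquad\psi(X)=\psi_0(TX).
\]
Outside $\{|TX|<1/c\}$ we have $\tilde v=v_1$. Inside this set, the vectors $Dg$ and $Dv_1\pm D\psi$ belong to $\{\Psi=L\}$, by (A1) and (A4). The set $\{\Psi=L\}=\{\Psi\le L\}$ is convex, so it contains $D\tilde v$. In view of \eqref{eq:top}, we conclude that $\sigma_1\in\partial\Psi(D\tilde v)$ a.e.\ in $\R^{5k}$.

By (A2) and Lemma \ref{lem:glue}, there is $c'=c'(k)$ such that $|D^2\tilde v|\le c'M^2K^{24}$, and $\tilde v=g$ for $|X|\le K^{-12}/(c'M)$. We now set
\[
v(X)=\frac{K^{-12}}{2c}\,\tilde v(2cX),\qquad\sigma(X)=\sigma_1(2cX),
\]
and replace $\Psi$ and $L$ by $K^{-12}\Psi(K^{12}\,\cdot\,)$ and $K^{-12}L(K^{12}\,\cdot\,)$. This gives (B1)--(B4).

For $k=1$, \eqref{eq:Phi-prop} and \eqref{eq:Psi1} show that $|\Psi-(K+1)b_+|\le|y|+|a|+cK$ before the rescaling. This gives (B5).
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:quadratic}}
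In Subsection 4.1 we construct a nonsmooth integrand and a singular profile. In Subsection 4.2 we give a condition under which a minimizer inherits the singularity of the profile. The two theorems are proved in Subsections 4.3 and 4.4. Until the dimension is raised at the end of each proof, we have $N=5k$ and $n=N+1$.

\subsection{Construction of the singular profile}
Let $\Lambda\ge0$. Suppose that we are given positive numbers $K_j,\kappa_j,\mu_j,M_j,\ell_j$ for $j\ge1$, with $K_j\ge c_*$, $1\le\kappa_j\le K_j$, and
\begin{equation}\label{eq:parameters}
M_1\ge c_*,\quad M_{j+1}-M_j\ge3c_*,\quad\ell_1\le\frac18,\quad2\ell_{j+1}\le\frac{\ell_j\rho_j}{M_{j+1}-M_j},
\end{equation}
where $\rho_j=K_j^{-12}/c_*$. Let $(\Psi_j,L_j,v_j,\sigma_j)$ be given by Proposition \ref{prop:step} with $(K,\kappa,M)=(K_j,\kappa_j,M_{j+1}-M_j)$. For $z,X\in\R^N$ and $J\ge1$, define
\begin{align*}
G(z)&=\Lambda\,\ee\cdot z+\sum_{j\ge1}\mu_j\Psi_j(z-M_j\ee),&
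\xi_J&=\Lambda\ee+\sum_{j<J}\mu_jDL_j,\\
u_J(X)&=M_1\ee\cdot X+\sum_{j<J}\ell_jv_j(X/\ell_j),&
\sigma^J(X)&=\Lambda\ee+\sum_{j<J}\mu_j\sigma_j(X/\ell_j).
\end{align*}
By (B1) and \eqref{eq:cone},
\begin{equation}\label{eq:inactive}
\Psi_j(z-M_j\ee)=0\qquad\text{for }|z|\le M_j/2.
\end{equation}
Hence $G$ is a finite convex function, nondecreasing in the direction $\ee$. The smooth functions $u_J$ converge uniformly to a function $u_\infty$.

By (B3) and \eqref{eq:parameters}, we have $Du_J=M_J\ee$ and $\sigma^J=\xi_J$ on $B_{2\ell_J}$. For $j<J$, on the annulus $A_j=B_{2\ell_j}\setminus B_{2\ell_{j+1}}$,
\begin{equation}\label{eq:annulus}
Du_J=M_j\ee+Dv_j(X/\ell_j),\qquad\sigma^J=\xi_j+\mu_j\sigma_j(X/\ell_j).
\end{equation}
The distribution $\dv\sigma^J$ is a bounded function. It vanishes on $B_{2\ell_J}$, and
\begin{equation}\label{eq:div-annulus}
|\dv\sigma^J|\le\frac{c_*\mu_j}{\ell_j}\Big(1+\frac{\kappa_j}{K_j}\,\sigma_j(X/\ell_j)\cdot\ee\Big)\qquad\text{a.e. on }A_j.
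\end{equation}

Fix $\vartheta\in C^\infty(\R^N;[0,1])$ with $\vartheta=0$ on $B_1$, $\vartheta=1$ outside $B_{3/2}$ and $|D\vartheta|\le3$. Put $\eps_j=\ell_j\rho_j/4$. By a \emph{barrier of level $j$} we mean one of the functions
\begin{equation}\label{eq:barrier}
V=u_J\pm\eps_j\vartheta(X/\ell_j)\quad\text{on }B_{2\ell_j},\qquad J>j.
\end{equation}
We also set
\[
\Gamma_j=B_{c_*}+\{r\ee:r\ge M_j\}.
\]

\begin{lem}\label{lem:barrier}
Every barrier \eqref{eq:barrier} satisfies $DV\in\Gamma_j$ and $\sigma^J\in\partial G(DV)$ a.e.\ on $B_{2\ell_j}$. The same holds for $u_J$.
\end{lem}

\begin{proof}
Let $Z_i=\conv(B(M_i\ee,c_*)\cup\{M_{i+1}\ee\})\subset\Gamma_i$. If $z\in Z_i$, then \eqref{eq:cone} and \eqref{eq:parameters} give
\[
z-M_l\ee\in c_*\ee+\Co\quad\text{for }l<i,\qquad z-M_l\ee\in-\Co\quad\text{for }l>i.
\]
By (B1) and (S1), it follows that
\[
\xi_i+\mu_i\,\partial\Psi_i(z-M_i\ee)\subset\partial G(z)\qquad\text{for }z\in Z_i.
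\]
In particular, $\xi_i\in\partial G(z)$ for $|z-M_i\ee|<\rho_i$. Together with \eqref{eq:annulus}, (B2) and (B3), this proves the assertion for $u_J$. The barrier differs from $u_J$ only on $B_{2\ell_j}\setminus B_{\ell_j}$. There we have $\sigma^J=\xi_j$ and $|DV-M_j\ee|\le\frac34\rho_j$.
\end{proof}

\subsection{Stability of the singularity}
Points of $\R^n=\R^N\times\R$ are written $(X,x_n)$, and gradients $Z=(z,\zeta)$. Functions of $X$ are regarded as functions on $\R^n$. Let
\[
Q_j=B_{2\ell_j}\times(-1,1),\qquad\Omega=Q_1.
\]
Note that $|\Omega|\le1$. The cut-off term in \eqref{eq:barrier} allows us to discard, at each level, the error made at the previous one.

\begin{lem}\label{lem:stability}
Let $F:\R^n\to\R$ be convex and bounded below. Suppose that $u_\infty\in W^{1,1}(\Omega)$, that $F(Du_\infty)\in L^1(\Omega)$, and that $u$ minimizes \eqref{eq:functional} in $u_\infty+W_0^{1,1}(\Omega)$. Assume that for every $j$, every barrier $V$ of level $j$ and every $w\in W_0^{1,1}(Q_j)$, the inequality
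\begin{equation}\label{eq:compare}
\int_{\{w\ne0\}}F(DV+Dw)\le\int_{\{w\ne0\}}F(DV)
\end{equation}
implies
\begin{equation}\label{eq:small}
\int_{Q_j}|w|\le\frac{\eps_{j+1}}{2n+1}\,|\{w\ne0\}|^{1+\frac1{2n}}.
\end{equation}
Then there is $c=c(n)$ such that, for all large $j$ and all intervals $I\subset(-1,1)$,
\begin{equation}\label{eq:blowup}
\fint_{B_{2\ell_j}\times I}|Du|\ge\frac{M_j}c.
\end{equation}
\end{lem}

\begin{proof}
We prove by induction on $j\ge1$ that
\begin{equation}\label{eq:pinch}
|u-u_\infty|\le\eps_{j+1}\qquad\text{a.e. on }Q_{j+1}.
\end{equation}
Let $V$ be the barrier \eqref{eq:barrier} with the plus sign, and let $m_J=\|u_\infty-u_J\|_{L^\infty}$. For $r\ge0$, put
\[
w=(u-V-m_J-r)_+\qquad\text{on }Q_j.
\]
Then $0\le w\le(u-u_\infty)_+$. If $j\ge2$, the induction hypothesis also gives $w=0$ for $|X|\ge\frac32\ell_j$. In either case $w\in W_0^{1,1}(Q_j)$.

Comparing $u$ with $u-w$, we obtain \eqref{eq:compare}, and hence \eqref{eq:small}. Lemma \ref{lem:level} gives $u-V-m_J\le\eps_{j+1}$ on $Q_j$. Since $V=u_J$ on $Q_{j+1}$, letting $J\to\infty$ proves the upper bound in \eqref{eq:pinch}. For the lower bound we use the minus sign and $w=-(V-m_J-r-u)_+$.

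Now take $0\le\varphi\in C_c^\infty(B_2\setminus\overline{B_1})$ on $\R^N$ with integral $1$, and let $\varphi_j(X)=\ell_j^{-N}\varphi(X/\ell_j)$. On the support of $\varphi_j$ we have $D_Xu_\infty=M_j\ee$. For $j\ge2$, an integration by parts and \eqref{eq:pinch} give
\[
\Big|\fint_I\int\varphi_jD_Xu\,dX\,dx_n-M_j\ee\Big|\le\frac{c\,\eps_j}{\ell_j}\le c.
\]
Since $M_j\to\infty$, this implies \eqref{eq:blowup}.
\end{proof}

\subsection{Conclusion under $(p,q)$-growth}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We first construct an example with $k=13$, $N=65$ and $n=66$, for a given $p\ge2$. Here $c$ may depend on $p$ but not on $R_0$ or $j$, while $C$ may also depend on $R_0$.

\smallskip
\textbf{Step 1: choice of parameters.} Let $R_0=R_0(p)$ be large and $R_{j+1}=R_j^{338}$. We take
\[
\ell_j=R_j^{-1},\quad K_j=R_j^{28},\quad\kappa_j=R_j^{26},\quad M_j=R_{j-1}^{1/p},\quad\mu_j=1,\quad\Lambda=R_0^{340}.
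\]
Since $\ell_j\rho_j/M_{j+1}=R_j^{-337-1/p}/c_*$, the conditions \eqref{eq:parameters} hold if $R_0$ is large. We have $K_j\kappa_j^{12}=R_j^{340}$, so (B1) gives
\begin{equation}\label{eq:gain}
DL_j\cdot\ee\ge R_j^{340},\qquad\xi_j\cdot\ee\ge R_{j-1}^{340}=R_{j-1}^2R_j.
\end{equation}
Define
\[
f(z,\zeta)=G(z+|\zeta|\ee)=\max\{G(z+\zeta\ee),G(z-\zeta\ee)\},\qquad P(Z)=\br Z^p.
\]
Both functions are convex, and $D^2P\ge p\br Z^{p-2}I\ge2I$.

\smallskip
\textbf{Step 2: calibration of the barriers.} Let $V$ be a barrier \eqref{eq:barrier} of level $j$. On $B_{2\ell_j}$, put
\[
g=\dv\big(\sigma^J+D_zP(D_XV,0)\big).
\]
We claim that
\begin{equation}\label{eq:absorb}
|g|\le\sigma^J\cdot\ee\qquad\text{a.e.}
\end{equation}
On $B_{2\ell_J}$ we have $g=0$. Consider $A_i$ with $j\le i<J$, and write $S=\sigma_i(X/\ell_i)\cdot\ee\ge0$. By \eqref{eq:annulus}, \eqref{eq:div-annulus} and \eqref{eq:gain},
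\[
\sigma^J\cdot\ee\ge R_{i-1}^2R_i+S,\qquad|\dv\sigma^J|\le c_*R_i+c_*R_i^{-1}S\le\tfrac12\sigma^J\cdot\ee.
\]
The remaining part of $g$ is bounded by $c\br{DV}^{p-2}|D^2V|$. At points where the first alternative of (B4) holds, which include those where $V\ne u_J$, this is at most
\[
cM_i^pR_i=cR_{i-1}R_i\le\tfrac12R_{i-1}^2R_i.
\]
At points where the second alternative holds, it is at most
\[
cM_{i+1}^pK_i^{12}R_i=cR_i^{338}\le\tfrac12R_i^{340}\le\tfrac12S.
\]
This proves \eqref{eq:absorb} for large $R_0$.

The vector field
\[
\Xi=\big(\sigma^J+D_zP(D_XV,0),\ -x_ng\big)
\]
is bounded and divergence free in $Q_j$. By Lemma \ref{lem:barrier} and \eqref{eq:absorb},
\[
f(z,\zeta)\ge G(D_XV)+\sigma^J\cdot(z-D_XV)+|g||\zeta|.
\]
Since $|x_n|<1$ and $\partial_\zeta P(z,0)=0$, we obtain
\begin{equation}\label{eq:calibration}
(f+P)(Z)\ge(f+P)(DV)+\Xi\cdot(Z-DV)+|Z-DV|^2
\end{equation}
for all $Z\in\R^n$, at almost every point of $Q_j$.

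\smallskip
\textbf{Step 3: the profile has finite energy.} We have $|Du_J|\le cM_{j+1}$ on $A_j$, and
\[
\sum_jM_{j+1}^p\ell_j^{65}=\sum_jR_j^{-64}<\infty.
\]
Hence $u_\infty\in W^{1,p}(\Omega)$. Since $\sigma_j$ is supported in $B_1$, (B2) yields
\[
\int\sigma_j\cdot\ee=-\int(\ee\cdot X)\dv\sigma_j\le c+cR_j^{-2}\int\sigma_j\cdot\ee.
\]
For large $R_0$ this gives $\int\sigma_j\cdot\ee\le c$, and then $\int|\dv\sigma_j|\le c$. We now fix $R_0$. By Lemma \ref{lem:barrier} and $|v_j|\le c_*$,
\begin{align*}
\int_{B_{2\ell_1}}\big(G(D_Xu_{j+1})-G(D_Xu_j)\big)&\le\int_{B_{\ell_j}}\sigma^{j+1}\cdot D_X(u_{j+1}-u_j)\\
&=\ell_j^{65}\int_{B_1}\sigma_j\cdot Dv_j\le c\,\ell_j^{65}.
\end{align*}
As $G\ge0$ on $\Gamma_1$, Fatou's lemma shows that $f(Du_\infty)\in L^1(\Omega)$.

\smallskip
\textbf{Step 4: the smooth integrand.} Let $c_1=338\cdot340$. Then $\Lip\Psi_j\le c_*R_j^{340}=c_*M_j^{c_1p}$. By \eqref{eq:inactive}, the Lipschitz constant of $f$ on $B(Z,2)$ satisfies
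\[
\mathcal L(Z)\le C\br Z^{c_1p}.
\]
Put $c_2=c_1+2\cdot338^3$ and $\varrho(Z)=\delta\br Z^{-c_2p}$, with a small $\delta>0$. We define
\[
F=f_\varrho+P.
\]
If $\delta$ is small enough, Lemma \ref{lem:smooth} gives $0\le f_\varrho-f\le1$ and
\begin{equation}\label{eq:Hessian}
-I\le D^2f_\varrho\le C\delta^{-1}\br Z^{(c_1+c_2)p}I.
\end{equation}
Therefore, up to an additive constant, $F$ satisfies \eqref{eq:pq} for every $q\ge c_3p$, where $c_3=c_1+c_2+1$. By Step 3 and the direct method, \eqref{eq:functional} has a minimizer $u$ in $u_\infty+W_0^{1,1}(\Omega)$, and $u\in W^{1,p}(\Omega)$.

\smallskip
\textbf{Step 5: the minimizer is singular.} We have $|z|\ge M_j$ on $\Gamma_j$. So Lemma~\ref{lem:smooth} gives
\[
f_\varrho-f\le C\delta M_j^{-2\cdot338^3p}=C\delta R_{j+1}^{-676}\qquad\text{on }\Gamma_j\times\{0\}.
\]
Suppose that $V$ and $w$ satisfy \eqref{eq:compare}. We use $F\ge f+P$, \eqref{eq:calibration} and $\int\Xi\cdot Dw=0$ to obtain
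\[
\int_{Q_j}|Dw|^2\le C\delta R_{j+1}^{-676}\,|\{w\ne0\}|.
\]
By \eqref{eq:Gagliardo} and H\"older's inequality,
\[
\int_{Q_j}|w|\le(C\delta)^{\frac12}R_{j+1}^{-338}\,|\{w\ne0\}|^{1+\frac1n}.
\]
Recall that $\eps_{j+1}=R_{j+1}^{-337}/(4c_*)$ and $|\Omega|\le1$. Hence \eqref{eq:small} holds for all $j$ if $\delta$ is small. By Lemma \ref{lem:stability} and Jensen's inequality, for large $j$,
\[
\int_{B_{2\ell_j}\times I}|Du|^q\ge c^{-q}|I|\,M_j^q\ell_j^{65}=c^{-q}|I|\,M_j^{q-65\cdot338p}.
\]
If $q\ge c_3p$, the right-hand side tends to infinity. Thus $Du$ is not in $L^q$ in any neighborhood of the origin.

\smallskip
\textbf{Step 6: the general case.} Let $c_0=66c_3$, and let $n,p,\alpha,q$ be as in the theorem. We perform the above construction with the exponent
\[
\bar p=\max\Big\{p,\frac{66}{1-\alpha}\Big\}
\]
in place of $p$. Then $q\ge c_3\bar p$, and $u\in C^{0,\alpha}$ by Morrey's embedding in $\R^{66}$. On $\R^n=\R^{66}\times\R^{n-66}$ we use the integrand
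\[
F(Z,Z')=f_\varrho(Z)+(1+|Z|^2+|Z'|^2)^{\bar p/2}+C.
\]
By \eqref{eq:Hessian}, it satisfies \eqref{eq:pq} with the exponents $\bar p,q$, and hence also with $p,q$. Since $F(Z,Z')\ge F(Z,0)$, Fubini's theorem shows that $u$, extended as a constant in the new variables, is a local minimizer. Replacing $u$ by $u(rx)/r$ with a small $r>0$ gives the example in $B_1$.
\end{proof}

\subsection{Conclusion under quadratic growth}
\begin{proof}[Proof of Theorem \ref{thm:quadratic}]
Let $k=1$, $N=5$ and $n=6$. In this proof all constants $c$ are absolute.

\smallskip
\textbf{Step 1: choice of parameters.} Put $\Lambda=0$, $\kappa_j=1$, $M=3c_*$, $M_j=(j-\frac12)M$ and $\ell_1=\frac18$. Once $\ell_j$ is known, choose $K_j\ge c_*$ so large that
\[
\mu_j\coloneqq\frac{2M}{K_j+1}\le\min\Big\{2^{-j},\frac{\ell_j}{8c_*^2}\Big\},
\]
and then choose $\ell_{j+1}$ according to \eqref{eq:parameters}. By (B1) and (B2) we have $|\sigma_j|\le c_*K_j$, so \eqref{eq:div-annulus} gives
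\begin{equation}\label{eq:half}
|\dv\sigma^J|\le\tfrac12.
\end{equation}
The function $\sum_j2M(b-M_j)_+$ is the piecewise affine interpolant of $b_+^2$ at the integer multiples of $M$. Therefore (B5) and $\sum_j\mu_j\le1$ imply
\begin{equation}\label{eq:Gquad}
|G(y,a,b)-b_+^2|\le c+|y|+|a|.
\end{equation}
Since $|Du_J|\le cj$ on $A_j$ and $\ell_j\le2^{-j}$, the gradients of $u_\infty$ and of all barriers are bounded in $L^{12}$ by an absolute constant.

\smallskip
\textbf{Step 2: the smooth integrand.} Let $(\delta_j)$ be a sequence in $(0,1]$, to be fixed in Step 3. Choose $g\in C^\infty(\R)$ with
\[
0<g(r)\le1+r_+,\qquad g'>0,\qquad g''>0,\qquad g(1+c_*-M_j)\le\delta_j\ \text{ for all }j.
\]
It is obtained by integrating twice a small positive function that decays fast enough. Set
\[
E(y,a,b,\zeta)=g\big(\sqrt{1+|y|^2+a^2+\zeta^2}-b\big).
\]
Then $D^2E>0$ everywhere, and $E\le\delta_j$ on $\Gamma_j\times\{0\}$. Define
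\[
f(Z)=\max\big\{G(z)+|\zeta|+E(Z),\ |Z|^2-c_4\big\}.
\]
By \eqref{eq:Gquad}, we can choose the absolute constant $c_4$ so that the first entry is the larger one on $\Gamma_1\times\{0\}$. Moreover,
\[
G(z)+|\zeta|+E(Z)\le b_+^2+c\big(1+|y|+|a|+|\zeta|+(-b)_+\big)\le|Z|^2+c.
\]
Thus $|f(Z)-|Z|^2|\le c$.

On every ball, both entries of the maximum remain convex after subtracting $\frac m2|Z|^2$ for some $m>0$, and so does $f$. Take $\varrho=\sum_i\lambda_i\chi_i$, where $(\chi_i)$ is a locally finite smooth partition of unity with compact supports and the numbers $\lambda_i>0$ are sufficiently small. Each compact set meets only finitely many of the sets $\Gamma_j$. Hence, by Lemma \ref{lem:smooth}, we can arrange that $F=f_\varrho$ satisfies
\begin{equation}\label{eq:Fquad}
\begin{gathered}
D^2F>0,\qquad\big|F(Z)-|Z|^2\big|\le c,\qquad F(z,\zeta)\ge G(z)+|\zeta|\qquad\text{on }\R^6,\\
F(z,0)\le G(z)+2\delta_j\qquad\text{for }z\in\Gamma_j.
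\end{gathered}
\end{equation}
Let $u$ be the minimizer of \eqref{eq:functional} in $u_\infty+W_0^{1,1}(\Omega)$.

\smallskip
\textbf{Step 3: the minimizer is singular.} Suppose that $V$ and $w$ satisfy \eqref{eq:compare}, and let $A=\{w\ne0\}$. The field $\Xi=(\sigma^J,-x_6\dv\sigma^J)$ is bounded and divergence free. By Lemma \ref{lem:barrier}, \eqref{eq:half} and \eqref{eq:Fquad},
\[
F(DV+Dw)\ge F(DV)-2\delta_j+\Xi\cdot Dw+\tfrac12|\partial_6w|.
\]
Integrating over $A$, we get $\int|\partial_6w|\le4\delta_j|A|$. From \eqref{eq:compare}, \eqref{eq:Fquad} and the $L^{12}$ bound of Step 1, we also have
\[
\int|Dw|^2\le c\int_A(1+|DV|^2)\le c|A|^{\frac56},\qquad\text{so that}\qquad\int|Dw|\le c|A|^{\frac{11}{12}}.
\]
Since $|A|\le1$, inequality \eqref{eq:Gagliardo} yields
\[
\int|w|\le c\,\delta_j^{\frac16}|A|^{1+\frac1{12}}.
\]
The numbers $\eps_j$ were fixed in Step 1, so we can choose $\delta_j$ for which \eqref{eq:small} holds. By Lemma \ref{lem:stability}, $Du$ is unbounded in every neighborhood of the origin.

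Finally, we replace $F$ by $\lambda^{-2}F(\lambda\,\cdot\,)$ and $u$ by $u/\lambda$, with $\lambda$ large. This reduces the constant in \eqref{eq:Fquad} to $\eps$. For $n>6$ we use the integrand $F(Z)+|Z'|^2$, and we pass to the unit ball as before.
\end{proof}

\appendix
\section{Mollification with variable radius}
\begin{proof}[Proof of Lemma \ref{lem:smooth}]
The formula
\[
f_\varrho(z)=\varrho(z)^{-n}\int f(z')\,\varphi\Big(\frac{z'-z}{\varrho(z)}\Big)\,dz'
\]
shows that $f_\varrho$ is smooth, and that locally uniform convergence of $f$ implies convergence of $f_\varrho$ in $C^2_{loc}$. Jensen's inequality gives $f_\varrho\ge f$, and the bound $f_\varrho-f\le\mathcal L\varrho$ is immediate.

To estimate the Hessian at a point $z$, we approximate $f$ by ordinary mollifications. We may thus assume that $f$ is smooth, with $|Df|\le\mathcal L(z)$ and $D^2f\ge mI$ on $B(z,1)$. With $A=I+\xi\otimes D\varrho(z)$, we have
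\[
D^2f_\varrho(z)=\int\Big(A^{\mathsf T}D^2f(z+\varrho\xi)A+\big(Df(z+\varrho\xi)\cdot\xi\big)D^2\varrho(z)\Big)\varphi(\xi)\,d\xi.
\]
The singular values of $A$ lie in $[\frac12,\frac32]$, which gives the lower bound. The upper bound follows from $|D^2f|\le\Delta f$ and
\[
\int\Delta f(z+\varrho\xi)\varphi(\xi)\,d\xi=-\frac1\varrho\int Df(z+\varrho\xi)\cdot D\varphi(\xi)\,d\xi\le\frac{c(n)\mathcal L(z)}{\varrho(z)}.\qedhere
\]
\end{proof}

\end{document}
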